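# Finite-time blow-up for the generalized Korteweg–de Vries equation for every supercritical power

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the focusing generalized Korteweg–de Vries equation has solutions of finite mass and energy that blow up in finite time for every $L^2$-supercritical power $p>5$, on the line and on the circle. For integer $p\ge 6$ the solutions are smooth. In the supercritical range, blow-up was previously known only for $p$ sufficiently close to $5$. The main step is the construction, for each $p>5$, of infinitely many positive self-similar profiles of finite energy. The proof uses no computer assistance.

## 1. Introduction

We consider
$$u_t+(u_{xx}+f(u))_x=0,\qquad f(u)=|u|^{p-1}u\quad\text{or}\quad f(u)=|u|^p. \tag{1}$$
For integer $p$, one of the two choices is $f(u)=u^p$. The equation conserves mass and energy, and is $L^2$-critical for $p=5$. For $p<5$, solutions in $H^1$ are global [8]. Whether $H^1$ solutions can blow up when $p>5$ is a long-standing problem. Unlike for the Schrödinger equation, no virial argument is known.

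### Previous results

For $p=5$, finite-time blow-up was proved by Martel and Merle [13]. See [14, 15] for later developments. For $p>5$, self-similar blow-up has been observed numerically for three decades [1, 2, 5], and the following has been proved.

* Bona and Weissler [3] constructed self-similar solutions, which do not belong to $\dot H^1$.
* Koch [9] constructed a positive self-similar profile of finite energy for $0<p-5\ll1$, by bifurcation from the soliton at $p=5$.
* Lan [10] proved stable self-similar blow-up in $H^1$ for $0<p-5\ll 1$. In the same range he obtained blow-up at $K$ prescribed points, for $K\le c|\log(p-5)|$ [11].

The results of Koch and Lan are perturbative in $p-5$. To my knowledge, neither a finite-energy profile nor an $H^1$ blow-up solution was known for any integer $p\geq6$.

### New results

Fix $p>5$ and put
$$\alpha=\frac2{p-1},\qquad \beta=1-\alpha,\qquad \gamma=\frac12-\alpha>0 .$$
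For $w>0$, the function
$$u(t,x)=\lambda^{-\alpha}w(-x/\lambda),\qquad \lambda=(3(T-t))^{1/3}, \tag{2}$$
solves (1) exactly when
$$w'''+(w^p)'=yw'+\alpha w. \tag{3}$$
We call $w$ a *profile* if it is a smooth positive solution of (3) on $\mathbb R$ and
$$\lim_{y\to\pm\infty}|y|^\alpha w(y)=c_\pm>0,\qquad |w^{(j)}(y)|\le C_j(1+|y|)^{-\alpha-j}\quad(j\ge0). \tag{4}$$
A profile belongs to $\dot H^1\cap L^{p+1}$, so it has finite energy.

**Theorem 1.** *For every $p>5$ there are infinitely many profiles. More precisely, there is a sequence of profiles whose numbers of local maxima tend to infinity.*

Profiles have infinite mass, but each one is realized by a solution of finite mass.

**Theorem 2.** *Let $p>5$, and let $\mathbb X$ be the real line or a circle. Let $x_1,\dots,x_K\in\mathbb X$ be distinct, and let $w_1,\dots,w_K$ be profiles. There are $T>0$, a solution $u\in C([0,T);H^2(\mathbb X))$ of (1), and smooth cutoffs $\chi_i$ with disjoint supports and $\chi_i=1$ near $x_i$, such that*
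$$u(t,x)-\sum_{i=1}^K\chi_i(x)\,\lambda^{-\alpha}w_i\Big(\frac{x_i-x}{\lambda}\Big)$$
*converges in $H^2$ as $t\uparrow T$. In particular, $u$ blows up exactly at $x_1,\dots,x_K$, and for some $C,C'>0$,*
$$\|u(t)\|_{L^\infty}\sim C\,(T-t)^{-\frac{2}{3(p-1)}},\qquad \|u_x(t)\|_{L^2}\sim C'\,(T-t)^{-\frac{p+3}{6(p-1)}}.$$
*If $p\geq 6$ is an integer and $f(u)=u^p$, then $u\in C^\infty([0,T);H^k)$ for every $k$.*

We do not prove stability. Nor do we prove that for every $p$ there is a profile with exactly one maximum.

### Method

The scheme resembles the construction by Donninger and Schörkhuber [6] of a self-similar profile for the cubic Schrödinger equation, which does not bifurcate from a critical soliton. They build the non-oscillatory behaviour at the irregular singular point into an explicit approximate solution, and replace the linearized operator by a nearby one with an explicit fundamental matrix. A contraction then gives a continuous one-parameter family. The one remaining obstruction is removed by the intermediate value theorem.

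In [6] the required sign change is verified by computer, for one equation. To reach all $p>5$, we use the contraction only near the singular point $y=-\infty$ (§3), and obtain the global information from differential inequalities. Some members of the resulting family cross zero (§6), and others grow to infinity (§7). The central point is that no member can touch zero tangentially (§4). Connectedness then produces the profiles (§8).

Theorem 2 is proved in §9 by solving backwards from the blow-up time. This idea goes back to Merle [16], and to Martel [12] for gKdV. For the use of errors that vanish to high order, see [4, 17].

## 2. Identities

We read $w^p$ in (3) as $|w|^{p-1}w$ when $w<0$. Put
$$P=p|w|^{p-1},\qquad q=P-y,\qquad F=w''+w^p-yw .$$
Then (3) can be written in either of the forms
$$w'''+qw'=\alpha w,\qquad F'=-\beta w. \tag{5}$$
The quantity $\mathcal E=\frac12w'^2+\frac{|w|^{p+1}}{p+1}+w^2+F^2$ satisfies $|\mathcal E'|\le C(1+|y|)\mathcal E$. Hence all solutions are global.

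The following identities hold on intervals where $w\ge0$. For $s\geq 0$ define
$$V(y,s)=\frac{s^{p+1}}{p+1}-\frac{ys^2}2-F(y)s,\qquad E=\frac12w'^2+V(y,w),\qquad E_s=E-V(y,s).$$
Then $w''=-\partial_sV(y,w)$. For constant $s$, with $\eta=w-s$,
$$E'=\gamma w^2,\qquad E_s'=\eta(\gamma\eta-\alpha s). \tag{6}$$
The first form of (5) gives
$$Z:=\tfrac12w''^2+\tfrac12qw'^2-\alpha ww',\qquad Z'=\tfrac12(P'-1-2\alpha)w'^2. \tag{7}$$

Our main tool is the function
$$S:=ww''-w'^2+\frac{p-1}{p+1}w^{p+1}=-2E-wF=wF+yw^2-w'^2-\frac{2w^{p+1}}{p+1}. \tag{8}$$
By (5) and (6),
$$S'=\alpha w^2-w'F,\qquad S''=(1+\alpha)ww'-w''F. \tag{9}$$
Differentiating once more, and using $qw-F=(p-1)w^p-w''$, we get
$$\begin{aligned}S'''+qS'&=(1+\alpha)w'^2+2ww''+\alpha w(qw-F)\\&=(1+\alpha)w'^2+(2-\alpha)ww''+2w^{p+1}\\&=(2-\alpha)S+3w'^2+\frac{6w^{p+1}}{p+1}.\end{aligned}$$
Therefore $\Theta:=SS''-\frac12S'^2+\frac12qS^2$ satisfies
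$$\Theta'=\Big(\frac32-\alpha\Big)S^2+\Big(3w'^2+\frac{6w^{p+1}}{p+1}\Big)S+\frac12P'S^2. \tag{10}$$
Quadratic expressions of this type are classical in the oscillation theory of third-order linear equations [7].

## 3. The non-oscillatory family

**Lemma 3.** *For each $c>0$ there is a solution $w_c$ of (3) such that, for all $j\ge0$,*
$$\partial_y^j\big(w_c-c|y|^{-\alpha}\big)=O(|y|^{-\alpha-3-j})\qquad(y\to-\infty). \tag{11}$$
*The map $c\mapsto w_c$ is continuous into $C^2_{\rm loc}(\mathbb R)$. For $c$ in a bounded set, the $w_c$ are positive on a common half-line $(-\infty,-x_0]$. As $c\to0$,*
$$\frac{w_c(y)}c\to\Phi(y):=\frac1{\Gamma(\alpha)}\int_0^\infty t^{\alpha-1}e^{yt-t^3/3}\,dt\quad\text{in }C^2_{\rm loc}(\mathbb R).$$

*Proof.* Write $w(y)=cv(x)$, where $x=-y$, and put $\mu=c^{p-1}$. The equation becomes
$$\mathcal R(v):=v'''+xv'+\alpha v+\mu(v^p)'=0 .$$
We let $\mu$ range over a compact interval $[0,\mu_0]$.

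We have $p\alpha=\alpha+2$ and $(x\partial_x+\alpha)x^{-\alpha-3j}=-3jx^{-\alpha-3j}$. So there are recursively determined polynomials $a_j(\mu)$, with $a_0=1$, such that
$$v_N=\sum_{j=0}^Na_j(\mu)x^{-\alpha-3j}\quad\text{satisfies}\quad \mathcal R(v_N)=O(x^{-\alpha-3N-3}).$$
This estimate may be differentiated.

Fix $N\ge2$. Write $v=v_N+h$ and $X=(h+h''/x,\ h'/\sqrt x,\ h''/x)$. The equation is equivalent to
$$X'=\sqrt x\,AX+x^{-1}\mathcal G(x,X),\qquad AX=(0,X_3,-X_2),$$
where
$$\mathcal G=(g-X_3,\,-X_2/2,\,g-X_3),\qquad g=-\alpha h-\mu\big((v_N+h)^p-v_N^p\big)'-\mathcal R(v_N).$$
Here $g$ depends on $X$ through $h=X_1-X_3$ and $h'=\sqrt xX_2$.

On the set $|X|\le x^{-3N}$, the term containing $\mu$ has Lipschitz constant $O(x^{-3/2})$ in $X$. Thus, for $x\ge x_0(N,\mu_0)$, the map $\mathcal G(x,\cdot)$ is $4$-Lipschitz on this set, and $|\mathcal G(x,0)|\le x^{-3N}$.

The approximate linear equation $X'=\sqrt xAX$ has the orthogonal fundamental matrix $\exp(\frac23x^{3/2}A)$. Consider
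$$X(x)=-\int_x^\infty \exp\!\big(\tfrac23(x^{3/2}-t^{3/2})A\big)\,\mathcal G(t,X(t))\,\frac{dt}t .$$
In the norm $\sup_{x\ge x_0}x^{3N}|X(x)|$, the right side maps the unit ball into the ball of radius $5/(3N)$, with Lipschitz constant $4/(3N)$. It therefore has a unique fixed point in the unit ball, and this fixed point is continuous in $\mu$.

Any solution with $(v-v_2)^{(j)}=o(x^{-6})$ for $j\le2$ satisfies the integral equation with $N=2$, and lies in the unit ball once $x_0$ is large. Hence the solution just constructed does not depend on $N$. Differentiating $h'''=-xh'+g$ gives inductively $h^{(j)}=O(x^{j-3N})$ for $j\le N$. Since $N$ is arbitrary, (11) follows.

Positivity and continuity follow from the construction and from continuous dependence for ordinary differential equations. Finally, integration by parts shows that $\Phi'''=y\Phi'+\alpha\Phi$. Expanding $e^{-t^3/3}$ shows that $\Phi(-x)$ has the required differentiable expansion, so it is the solution with $\mu=0$. ∎

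By (11), as $y\to-\infty$,
$$F\sim c|y|^\beta,\qquad -E\sim\tfrac12c^2|y|^{2\gamma},\qquad Z\sim-\tfrac12\alpha^2c^2|y|^{-2\alpha-1}, \tag{12}$$
$$S\sim\Big(\alpha c^2+\frac{p-1}{p+1}c^{p+1}\Big)|y|^{-2\alpha-2},\qquad \Theta\to0. \tag{13}$$

## 4. No tangential zeros

In this section $w=w_c$, with $c>0$ arbitrary.

**Lemma 4.** *If $w>0$ and $F>0$ on $(-\infty,y_1)$, then $S>0$ on $(-\infty,y_1]$.*

*Proof.* We first prove a comparison:
$$a<b\le y_1\ \text{ and }\ w\le w(a)\text{ on }[a,b]\quad\Longrightarrow\quad S(b)>S(a). \tag{14}$$
Put $s=w(a)$. On $(a,b)$ we have $(-2E-sF)'=w(\beta s-2\gamma w)\geq\alpha sw>0$. Since $F(b)\ge0$,
$$S(b)\ge(-2E-sF)(b)>(-2E-sF)(a)=S(a).$$

By (13), $S>0$ near $-\infty$. Suppose $S$ has a first zero $y_0\le y_1$. The function $w$ attains its maximum over $(-\infty,y_0]$. By (14), it can do so only at $y_0$.

Let $s\in(0,w(y_0))$ be a regular value of $w$. Its preimages in $(-\infty,y_0)$ are points $z_0<z_1<\dots<z_{2n}$ with $\operatorname{sgn}w'(z_j)=(-1)^j$. On $[z_{2j-1},z_{2j}]$ we have $w\le s$, so (14) gives $S(z_{2j})>S(z_{2j-1})>0$. Hence
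$$\sum_{y<y_0,\ w(y)=s}\operatorname{sgn}w'(y)\,S(y)^2>0 .$$
By Sard's theorem and the area formula,
$$\int_{-\infty}^{y_0}P'S^2\,dy=\int_0^{w(y_0)}p(p-1)s^{p-2}\sum_{y<y_0,\ w(y)=s}\operatorname{sgn}w'(y)\,S(y)^2\,ds>0.$$
Integrating (10) now gives $\Theta(y_0)>0$. But $S(y_0)=0$ gives $\Theta(y_0)=-\frac12S'(y_0)^2\le0$, a contradiction. ∎

Call $y$ a *record point* if $0<w\le w(y)$ on $(-\infty,y]$.

**Corollary 5.**

(a) *If $y_0$ is the first zero of $w$, then $w'(y_0)<0$.*

(b) *The functions $w$, $F$ and $S$ are positive on $(-\infty,0]$.*

(c) *If $y>0$ is a record point and $w''(y)\le0$, then $P(y)>2y$.*

(d) *If $w>0$ on $(-\infty,y]$ and $w'(y)=w''(y)=0$, then $y$ is a record point.*

*Proof.* (a) Suppose $F(y_0)\ge0$. Then $F>0$ before $y_0$ by (5), and Lemma 4 contradicts $S(y_0)=-w'(y_0)^2$. So $w''(y_0)=F(y_0)<0$. Since $w>0$ to the left of $y_0$, this forces $w'(y_0)<0$.

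(b) By the proof of (a), $w$ cannot vanish before or at the first zero of $F$. If $F$ has a first zero $y_1$, then $S(y_1)>0$, and the last expression in (8) forces $y_1>0$. Now apply Lemma 4.

(c) We have $F(y)\ge F(0)-\beta yw(y)>-\beta yw(y)$. Thus $w^p\ge w''+w^p>\alpha yw$ at $y$, and $P>p\alpha y>2y$.

(d) Since $w'''(y)=\alpha w(y)>0$, we have $w<s:=w(y)$ just to the left of $y$. If $y$ is not a record point, there is $a<y$ with $w(a)=s$ and $w<s$ on $(a,y)$. By (6), $E_s$ increases strictly on $[a,y]$. This gives $0=w'(y)^2>w'(a)^2$, which is impossible. ∎

## 5. Eventually decreasing solutions are profiles

**Lemma 6.** *If $w=w_c$ is positive on $\mathbb R$ and $w'\le0$ for all large $y$, then $w$ is a profile.*

*Proof.* Only the behaviour at $+\infty$ is in question. Both $w$ and $P$ are bounded. We use the following fact.

$(*)$ If $g$ has at most polynomial growth and $g''=(y-P)g+O(y^{-\sigma})$ with $\sigma\geq0$, then $g=O(y^{-\sigma-1})$.

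To prove it, use the maximum principle on a far half-line to compare $\pm g$ with $Cy^{-\sigma-1}+\varepsilon e^y$, and let $\varepsilon\to0$.

By (5), $F=O(y)$. So $w''=O(y)$ and $w'=O(y^2)$. Applying $(*)$ to $w'$ gives $w'=O(1/y)$. Then $w'''=O(1)$, and $w''\to0$ by interpolation.

Thus $G=w''+w^p$ is bounded. Since $(y^{-\beta}F)'=-\beta y^{-\beta-1}G$, there is a constant $c_+$ with
$$F=-c_+y^\beta+\beta y^\beta\int_y^\infty G(t)\,t^{-\beta-1}dt,\qquad w=\frac{G-F}y=c_+y^{-\alpha}+O(1/y).$$
It follows that $c_+\ge0$, and that $w$, $G$ and $S$ tend to zero.

Suppose $c_+=0$. Then $F\to0$, so the decreasing function $F$ is positive on $\mathbb R$. Lemma 4 gives $S>0$, and (9) gives $S'>0$ for large $y$. This contradicts $S\to0$. Hence $c_+>0$.

Now $w\asymp y^{-\alpha}$, and (3) shows that every derivative of $w$ has at most polynomial growth. Let $j\geq1$, and assume the bounds (4) for all orders less than $j$. Then $(w^p)^{(j)}=Pw^{(j)}+O(y^{-p\alpha-j})$. Differentiating (3) $j-1$ times gives
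$$(w^{(j)})''=(y-P)w^{(j)}+O(y^{-\alpha-j+1}).$$
By $(*)$, the bound of order $j$ follows. ∎

## 6. A distant soliton overshoots

A small solution that starts to rise far to the right develops a soliton-shaped hump. Because $\gamma>0$, the quantity $E_s$ gains enough across this hump to carry the solution through zero.

**Lemma 7.** *There is $Y_0$ such that every solution of (3) satisfying*
$$0<w(y_1)\le1,\qquad 0\le w'(y_1)\le1,\qquad 0\le w''(y_1)\le1$$
*at some $y_1\ge Y_0$ has a zero in $(y_1,\infty)$.*

*Proof.* Otherwise there is a sequence of such solutions with $y_1\to\infty$, each positive on $[y_1,\infty)$. We work far along this sequence, with constants independent of its index. Put $s=w(y_1)$ and $\eta=w-s$.

*Step 1: the ascent.* As long as $P<y$, equation (5) shows that $w',w''\ge0$ and $w'''\ge\alpha w$. In this range $w(y+t)\ge w(y)(1+\alpha t^3/6)$ for $t\geq0$. So there is a first point $\Lambda>y_1$ with $P(\Lambda)=\Lambda$, and
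$$w(y)\le\frac{C\Lambda^{\alpha/2}}{1+(\Lambda-y)^3}\qquad(y_1\le y\le\Lambda). \tag{15}$$
Since $|F(y_1)|+|E(y_1)|\le Cy_1$, we obtain $|F(\Lambda)|+|E(\Lambda)|\le C\Lambda$ from (5), (6) and (15).

Put $W(t)=\Lambda^{-\alpha/2}w(\Lambda+t/\sqrt\Lambda)$ and $\tilde F(t)=\Lambda^{-1-\alpha/2}F(\Lambda+t/\sqrt\Lambda)$. Then
$$W''=(1+t\Lambda^{-3/2})W-W^p+\tilde F,\qquad \tilde F'=-\beta\Lambda^{-3/2}W.$$
Moreover $W(0)=p^{-\alpha/2}$, $W'(0)\ge0$, $\tilde F(0)\to0$ and $\Lambda^{-1-\alpha}E(\Lambda)\to0$. Hence $W$ converges in $C^1_{\rm loc}$ to the solution $Q$ of
$$Q''=Q-Q^p,\qquad Q'^2=Q^2-\frac{2Q^{p+1}}{p+1},\qquad Q(0)=p^{-\alpha/2},\quad Q'(0)>0.$$
This is a translate of the positive soliton. Fix $t_0>0$ with $Q'(t_0)<0$ and $pQ(t_0)^{p-1}<\frac12$. At $y_2=\Lambda+t_0/\sqrt\Lambda$ we then have $w'(y_2)<0$ and $P(y_2)<\Lambda/2$.

*Step 2: the gain.* We have $E_s(y_1)\ge0$. By (6), $E_s'$ is negative only where $0<\eta<\alpha s/\gamma$, and there $E_s'\ge-\alpha s\eta$.

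Consider the initial part of $[y_1,\Lambda]$ on which $\eta\le\alpha s/\gamma$. There $P\le C$, so $w'''\ge\frac12y_1w'$. Two integrations give $w''\ge\frac12y_1\eta$ and $w'^2\ge\frac12y_1\eta^2$. The total decrease of $E_s$ on $[y_1,\Lambda]$ is therefore at most $Cs^2/\sqrt{y_1}$.

This is $O(\Lambda^{-1/2})$. That is clear if $y_1\ge\Lambda/2$, and otherwise (15) gives $s\le C\Lambda^{\alpha/2-3}$.

On $[\Lambda,y_2]$ we have $\eta\asymp\Lambda^{\alpha/2}$. So $E_s$ gains at least a fixed positive multiple of $\Lambda^{\alpha-1/2}=\Lambda^{-\gamma}$ there. Thus, for a fixed $\kappa>0$,
$$E_s(y_2)\ge3\kappa\Lambda^{-\gamma}.$$

*Step 3: the descent.* Let $[y_2,y_3]$ be the maximal subinterval of $[y_2,y_2+1]$ starting at $y_2$ on which $w'\le0$ and $E_s\ge2\kappa\Lambda^{-\gamma}$.

The function $\partial_sV(y,s)$ equals $-w''(y_1)$ at $y_1$, and its $y$-derivative is $\beta w-s$. By (15) and Step 1, it is $O(\Lambda^{\alpha/2})$ on $[y_2,y_3]$. On this interval we also have $p\sigma^{p-1}-y\le-\Lambda/2$ for all $\sigma$ between $s$ and $w$. Taylor's formula gives
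$$V(y,w)-V(y,s)\le C\Lambda^{\alpha/2}|\eta|-\tfrac14\Lambda\eta^2\le C\Lambda^{\alpha-1}-\tfrac18\Lambda\eta^2.$$
Since $\Lambda^{\alpha-1}=o(\Lambda^{-\gamma})$, we conclude that
$$\tfrac12w'^2\ge\kappa\Lambda^{-\gamma}+\tfrac18\Lambda\eta^2\qquad\text{on }[y_2,y_3].$$

This has three consequences. First, $w'(y_3)<0$. Second, $|\eta|\le2|w'|/\sqrt\Lambda$, so as in Step 2 the decrease of $E_s$ is $O(\Lambda^{-1/2})$. Hence $E_s(y_3)>2\kappa\Lambda^{-\gamma}$. Third, since $w>0$ implies $\eta>-1$,
$$y_3-y_2\le\int_{-1}^{C\Lambda^{\alpha/2}}\frac{d\eta}{\sqrt{2\kappa\Lambda^{-\gamma}+\Lambda\eta^2/4}}\le\frac{C\log\Lambda}{\sqrt\Lambda}<1.$$
Together these contradict the maximality of $y_3$. ∎

## 7. Trapped solutions

**Lemma 8.** *There are $\delta>0$ and $R>0$ with the following property. Suppose a solution of (3) satisfies, at some point $y=y_1$,*
$$w>0,\quad P>R,\quad -4P<y<P/2,\quad |w'|<\delta w\sqrt P,\quad |w''|<\delta wP. \tag{16}$$
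*Then $w>0$ on $[y_1,\infty)$, and $w(y)\to\infty$ as $y\to\infty$.*

*Proof.* We show that $w$ stays near a local minimum $b(y)$ of $V(y,\cdot)$, defined by $b^p-yb=F$. At $y_1$, with $b=tw$, this equation reads
$$\frac{t^p-1}p-\frac yP(t-1)=\frac{w''}{wP}.$$
By (16), it has a solution $t=1+O(\delta)$. Put
$$B=pb^{p-1},\qquad k=B-y,\qquad r=\frac Bk,\qquad d=\frac{\alpha b}k,$$
$$\eta=w-b,\qquad \xi=w'-d,\qquad a=\frac{|\eta|}b+\frac{|\xi|}{b\sqrt B}.$$
Then $a(y_1)=O(\delta+R^{-3/2})$. We continue $b$ by the implicit function theorem as long as
$$-5<y/B<2/3,\qquad B>R/2,\qquad a<a_0, \tag{17}$$
where $a_0=a_0(p)$ is small. These conditions hold at $y_1$ if $\delta$ is small and $R$ is large. Under (17) we have $k\asymp B$. All implied constants below depend only on $p$.

*The slow variables.* Differentiating the equation for $b$ gives $kb'=\alpha b-\beta\eta$. Hence
$$\frac{b'}b=\frac{\alpha+O(a)}k,\qquad \frac{B'}B=\frac{2+O(a)}k,\qquad \frac{k'}k=\frac{2r-1+O(a)}k,\qquad d'=O(bB^{-2}). \tag{18}$$
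In particular, $B'$ is bounded below by a positive constant. Also,
$$B\,(y/B)'=1-(2+O(a))\,y/k$$
is positive when $y/B=-5$ and negative when $y/B=2/3$. So only the last condition in (17) can fail.

*The oscillation.* We have
$$\eta'=\xi+\frac{\beta\eta}k,\qquad \xi'=-\partial_sV(y,w)-d',\qquad \partial_sV(y,w)=k\eta+\frac{B\eta^2}{\alpha b}+O(Bba^3).$$
Let
$$I=\tfrac12\xi^2+V(y,w)-V(y,b)=\tfrac12(\xi^2+k\eta^2)+O(Bb^2a^3),$$
and abbreviate $\omega=a^3+aB^{-3/2}$. Since $\partial_sV(y,b)=0$, the computation behind (6) gives
$$I'=d\,\partial_sV(y,w)-\alpha b\eta+\gamma\eta^2-\xi d'=(r+\gamma)\eta^2+O(b^2\omega).$$
Moreover,
$$(\eta\xi)'=\xi^2-k\eta^2+O(Bb^2\omega),\qquad \Big(\frac{r+\gamma}k\Big)'=O(B^{-2}).$$
So the corrected energy $J=I+\frac{r+\gamma}{2k}\eta\xi$ satisfies $J\asymp Bb^2a^2$ and
$$J'=\frac{r+\gamma}{2k}(\xi^2+k\eta^2)+O(b^2\omega)=\frac{r+\gamma}kJ+O(b^2\omega).$$

Now set $L=J/(b^2\sqrt{Bk})$, so that $L\asymp a^2$. By (18), the logarithmic derivative of $b^2\sqrt{Bk}$ is $(r+\frac12+2\alpha+O(a))/k$. Since $\gamma=\frac12-\alpha$, we obtain
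$$kL'=-3\alpha L+O\big(L^{3/2}+R^{-3/2}L^{1/2}\big).$$

Choose $\varepsilon>0$ so small that $L\le\varepsilon^2$ implies $a\le a_0/2$ and makes the first error term at most $\alpha L$. Then take $R$ large and $\delta$ small, so that $L(y_1)<\varepsilon^2$, and so that $L'<0$ whenever $L=\varepsilon^2$.

It follows that (17) holds for all $y\ge y_1$. Thus $B\to\infty$ and $w\ge(1-a_0)b$, which proves the lemma. ∎

Let $\mathcal T$ be the set of $c>0$ for which there is a point $y_1$ such that $w_c>0$ on $(-\infty,y_1]$ and (16) holds at $y_1$. This set is open by Lemma 3.

**Lemma 9.** *We have $c\in\mathcal T$ in each of the following cases.*

(a) *$c$ is sufficiently large.*

(b) *For some $y\ge R$, $w_c>0$ on $(-\infty,y]$ and $w_c'(y)=w_c''(y)=0$.*

(c) *$w_c>0$ on $\mathbb R$, and $w_c'\ge0$ for all large $y$.*

*Proof.* Write $w=w_c$.

(a) By Corollary 5(b), there is a first point $y_1<0$ with $y_1=-3P(y_1)$. On $(-\infty,y_1]$ we have $q\ge4P$.

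Wherever $Z<0$ on this half-line, the definition of $Z$ gives
$$0<w'<\frac{2\alpha w}q,\qquad |w''|\le\frac{\alpha w}{\sqrt q}. \tag{19}$$
At such points $P'=2Pw'/(\alpha w)<4P/q\le1$, so $Z'<0$ by (7). Since $Z<0$ near $-\infty$, (19) holds on all of $(-\infty,y_1]$. Thus (16) holds at $y_1$ if $|y_1|$ is large. It remains to show that $y_1\to-\infty$ as $c\to\infty$.

On $(-\infty,0]$,
$$\big(-EF^{-2\gamma/\beta}\big)'=\gamma wSF^{-1-2\gamma/\beta}>0 .$$
By (12), it follows that $-EF^{-2\gamma/\beta}\ge\frac12c^{1/\beta}$ there.

Suppose $y_1\ge-M$, where $M\ge1$. At $y=-M$ we have $P\le M/3$, so $w\le C_M$. At the same point, (19) gives $-E\le C_Mw^2$, while $S>0$ and (8) give $F>Mw$. Hence
$$c^{1/\beta}\le C_Mw^{2-2\gamma/\beta}=C_Mw^{1/\beta}\le C_M'.$$
So $c$ is bounded in terms of $M$, as required.

(b) By Corollary 5(d) and (c), $P(y)>2y$. So (16) holds at $y$.

(c) If $w$ were bounded, (5) would bound $w'''$ below by a positive constant for large $y$, which is impossible. So $w\to\infty$, and all large $y$ are record points.

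Suppose first that $w'$ has local minima at arbitrarily large $y$. At these points $w''=0$ and $w'''\ge0$. Corollary 5(c) gives $P>2y$, and (5) gives $0\le w'\le\alpha w/q\le2\alpha w/P$. So (16) holds at one of them.

Otherwise $w'$ is eventually monotone. If it were eventually nondecreasing, then $w'\ge m$ and $w\ge my/2$ for some $m>0$ and all large $y$. This would give $w'''=\alpha w-qw'\to-\infty$, a contradiction.

Hence $w''\le0$ for all large $y$. Then $w'$ is bounded, $P>2y$ by Corollary 5(c), and $w''\to0$ along a sequence tending to infinity. Again (16) holds at some point. ∎

## 8. Proof of Theorem 1

Define
$$\mathcal A=\{c>0: w_c\text{ has a zero}\},$$
$$\Sigma=\{c>0: w_c>0\text{ on }\mathbb R\text{ and }w_c'\le0\text{ for all large }y\}.$$
By Lemma 6, each $c\in\Sigma$ gives a profile. By Lemma 8, the sets $\mathcal A$, $\Sigma$ and $\mathcal T$ are disjoint. By Lemma 3 and Corollary 5(a), $\mathcal A$ is open, and the first zero $y_0(c)$ is continuous on $\mathcal A$.

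*Step 1: $\mathcal A$ contains all small $c$.* The functions $\Phi,\Phi',\Phi''$ are positive. By Lemma 3, for small $c$ the solution $w_c$ satisfies the hypothesis of Lemma 7 at $Y_0$.

*Step 2: $\mathcal A\cup\Sigma$ is open.* Let $c_0\in\Sigma$. By (4), there is $Y\ge Y_0$ at which $w_{c_0}$ satisfies
$$w<1,\qquad w'<0,\qquad Z<\tfrac12.$$
The same inequalities hold for $c$ near $c_0$.

Suppose such a $c$ is not in $\mathcal A\cup\Sigma$. Then $w_c>0$ on $\mathbb R$, and $w_c'$ has a first zero $y_1$ to the right of $Y$. On $[Y,y_1]$ we have $P'\le0$, so $Z$ decreases by (7). Hence at $y_1$,
$$0<w_c<1,\qquad w_c'=0,\qquad 0\le w_c''<1.$$
Lemma 7 now gives a zero of $w_c$, a contradiction.

*Step 3: the endpoint.* Let
$$c_*=\sup\{c:(0,c)\subset\mathcal A\cup\Sigma\}.$$
By Step 1 and Lemma 9(a), $0<c_*<\infty$. Since $\mathcal A\cup\Sigma$ and $\mathcal T$ are disjoint open sets, $c_*$ belongs to neither. So $w_{c_*}$ is positive. By the definition of $\Sigma$ and Lemma 9(c), $w_{c_*}'$ takes both signs at arbitrarily large $y$.

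*Step 4: $\Sigma$ accumulates at $c_*$.* Otherwise some interval $\mathcal I=(c_*-\varepsilon,c_*)$ lies in $\mathcal A$. Choose $Y\ge R$ with $w_{c_*}'(Y)\ne0$. After shrinking $\mathcal I$, we have $y_0(c)>Y$ and $w_c'(Y)\ne0$ for all $c\in \mathcal I$.

For these $c$, the function $w_c'$ is nonzero at both ends of $[Y,y_0(c)]$. By Lemma 9(b), its zeros in this interval are simple. Their number is therefore finite and locally constant in $c$, hence constant on $\mathcal I$.

However, as $c\to c_*$ we have $y_0(c)\to\infty$ and $w_c'\to w_{c_*}'$ locally uniformly. By Step 3, the number of zeros tends to infinity. This is a contradiction.

So there are $c_n\in\Sigma$ with $c_n\to c_*$. By Step 3 and locally uniform convergence of the derivatives, the number of local maxima of the profile $w_{c_n}$ tends to infinity. ∎

## 9. Proof of Theorem 2

Put $\tau=T-t$, so that $\lambda=(3\tau)^{1/3}$. Equation (1) becomes
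$$u_\tau=\mathcal K(u):=(u_{xx}+f(u))_x .$$
We call a function of $\tau$ *flat* if it is $O(\tau^N)$ as $\tau\to0$ for every $N$.

### An approximate solution

Choose $\rho>0$ so small that the intervals $|x-x_i|<5\rho$ are embedded in $\mathbb X$ and disjoint. On the $i$-th interval,
$$U_i(\tau,x)=\lambda^{-\alpha}w_i((x_i-x)/\lambda)$$
is an exact solution. By (4),
$$U_i\asymp(\lambda+|x-x_i|)^{-\alpha},\qquad |\partial_x^jU_i|\le C_j(\lambda+|x-x_i|)^{-\alpha-j}.$$

On $D_i=\{\rho\le|x-x_i|\le4\rho\}$, the function $U_i$ is bounded away from zero for small $\tau$, and all its $x$-derivatives are bounded. By the equation, all its space-time derivatives are bounded there. So $U_i$ extends smoothly to $\tau=0$ on $D_i$, with a positive trace.

Choose a smooth positive function $g$ on $\mathbb X$ that equals $U_i(0,\cdot)$ on each $D_i$. If $\mathbb X=\mathbb R$, require also that $g=e^{-|x|}$ for large $|x|$. Let $C_b^\infty$ be the space of smooth functions that are bounded together with all their derivatives. Then $g'/g$ and $g^{p-1}$ belong to $C_b^\infty$.

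Consequently, $u_\tau=\mathcal K(u)$ has a formal solution $g\,(1+\sum_{j\ge1}h_j\tau^j)$, with recursively determined $h_j\in C_b^\infty$. By Borel's lemma, there is $h\in C^\infty([0,1];C_b^\infty)$ with Taylor series $\sum_{j\geq1} h_j\tau^j$. For small $\tau$ we have $|h|\le\frac12$. Then $U_0=g(1+h)$ is positive, and $\mathcal K(U_0)-\partial_\tau U_0$ is flat in every $H^k$.

The recursion for the Taylor coefficients is local in $x$. Therefore $U_i-U_0$ is flat on $D_i$, together with all its derivatives.

Let $\chi_i$ be a cutoff with values in $[0,1]$, equal to $1$ for $|x-x_i|\le2\rho$ and to $0$ for $|x-x_i|\ge3\rho$. Set
$$U=\sum_{i=1}^K\chi_iU_i+\Big(1-\sum_{i=1}^K\chi_i\Big)U_0,\qquad \Psi=\mathcal K(U)-U_\tau .$$
Then $\Psi$ is flat in every $H^k$. Moreover, the rescaled function $W(\tau,y)=\lambda^\alpha U(\tau,\lambda y)$ and each of its $y$-derivatives are bounded uniformly for small $\tau$.

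### The energy estimate

Suppose $k\ge2$, $f\in C^{k+2}$, $e\in H^{k+1}$ and $\|e\|_{H^2}\le1$. We claim that
$$\big|\big\langle\partial_y\big(f(W+e)-f(W)\big),e\big\rangle_{H^k}\big|\le C_k\|e\|_{H^k}^2. \tag{20}$$

Put $m=f'(W+e)-f'(W)$. The derivative in (20) equals $f'(W)e_y+me_y+mW_y$. The Sobolev and Moser inequalities give $\|e\|_{W^{1,\infty}}+\|m\|_{W^{1,\infty}}\le C$ and $\|m\|_{H^k}\le C_k\|e\|_{H^k}$. Integration by parts and the standard commutator estimate give
$$|\langle me_y,e\rangle_{H^k}|\le C_k\big(\|m_y\|_{L^\infty}\|e\|_{H^k}+\|m\|_{H^k}\|e_y\|_{L^\infty}\big)\|e\|_{H^k}.$$
The term $f'(W)e_y$ is handled by integration by parts, and $mW_y$ is bounded directly. This proves (20). The constants are uniform on circles whose length is bounded below.

Since $p>5$, we have $f\in C^5$. So (20) is available for $k=2,3$, and for every $k\geq2$ when $f$ is a polynomial. From now on $k$ takes only these values.

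### The exact solution

Let $\Pi_n$ be the Fourier projection onto frequencies of modulus at most $n$. For large $n$ and $\tau\ge1/n$, solve the following ordinary differential equation in $\Pi_nL^2$:
$$\partial_\tau v_n=\Pi_n\big[\partial_x^3v_n+\partial_x\big(f(U+v_n)-f(U)\big)+\Psi\big],\qquad v_n(1/n)=0.$$
Let $N_k(\tau)$ be the $H^k$ norm of $y\mapsto\lambda^\alpha v_n(\tau,\lambda y)$, so that
$$N_k^2=\sum_{j=0}^k\lambda^{2j+2\alpha-1}\|\partial_x^jv_n\|_{L^2}^2 .$$

When we differentiate $N_k^2$, the projection drops out and the third-order term contributes zero. The weights contribute $O(N_k^2/\tau)$. By homogeneity of $f$, the nonlinear term contributes $2\lambda^{-3}$ times the inner product in (20). Hence, as long as $N_2\le1$, for every $M$,
$$N_k'\le\frac{C_k}\tau N_k+C_{k,M}\,\tau^M .$$
For $M\ge C_k$, integration gives $N_k(\tau)\le C_{k,M}\tau^{M+1}$, uniformly in $n$.

The case $k=2$ shows that there is $T>0$, independent of $n$, such that $v_n$ exists and $N_2<1$ on $[1/n,T]$. The bounds for all the admissible $k$ then hold on this same interval.

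Thus $v_n$ is bounded in $H^3$ and $\partial_\tau v_n$ is bounded in $L^2$, locally uniformly in $\tau\in(0,T]$. By the Arzelà–Ascoli theorem, a subsequence converges in $C_{\rm loc}((0,T];H^2_{\rm loc})$. Its limit $v$ is flat in $H^3$, and $U+v$ solves $u_\tau=\mathcal K(u)$. Since $v$ is locally Lipschitz with values in $L^2$, interpolation shows that it is continuous in $H^2$.

So $u(t)=(U+v)(T-t)$ belongs to $C([0,T);H^2)$ and solves (1). As $t\uparrow T$,
$$u-\sum_i\chi_iU_i\to\Big(1-\sum_i\chi_i\Big)g\qquad\text{in }H^2.$$
Together with (4), this gives
$$\|u\|_{L^\infty}=\lambda^{-\alpha}\max_i\|w_i\|_{L^\infty}+O(1),\qquad \|u_x\|_{L^2}=\lambda^{-\alpha-\frac12}\Big(\sum_i\|w_i'\|_{L^2}^2\Big)^{1/2}+O(1),$$
which are the stated rates.

If $f$ is a polynomial, the same argument gives continuity in every $H^k$. Smoothness in time then follows from the equation. ∎
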